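\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[a4paper,margin=3.2cm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\title{Fully coupled fast--slow systems with intermittent drivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove homogenisation for deterministic fast--slow systems whose fast variable is iterated by an intermittent interval map that itself depends on the slow variable. The result covers every order of tangency $\gamma\in(0,1)$ at the neutral fixed point, slow variables of any dimension, and forcing terms without product structure. For $\gamma>1/2$ the limit is driven by a stable process. It solves a Marcus equation whose driver is a forward integral of a function of the solution. For $\gamma=1/2$ the same equation arises with a Brownian motion, and for $\gamma<1/2$ we obtain a diffusion with a linear response term in its drift. By stretching time at the jumps, we establish convergence in the space of decorated paths under a Skorokhod-type $p$-variation metric, for every $p>\min\{1/\gamma,2\}$.
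\end{abstract}

\tableofcontents

\section{Introduction}
We determine the limit, as $\eps\to0$, of the slow variable in the deterministic system
\begin{equation}\label{system}
 x^{(k+1)}=x^{(k)}+\eps\,b(x^{(k)},y^{(k)})+\delta\,a(x^{(k)},y^{(k)}),\qquad
 y^{(k+1)}=T_{x^{(k)}}\,y^{(k)}
\end{equation}
on $\RR^d\times[0,1]$, in which only $y^{(0)}$ is random. Each $T_x$ is an intermittent map in the spirit of \cite{LSV}. It has two full branches, and $T_xy=y+\beta(x,y)y^{1+\gamma}$ on the left one, where $\gamma\in(0,1)$. The function $b(x,\cdot)$ is centred under the absolutely continuous invariant probability $\mu_x$ of $T_x$. The system is called \textbf{fully coupled} because $T_x$ depends on $x$. Put $\alpha:=1/\gamma$ and
\begin{equation}\label{delta}
 \delta:=\eps^\alpha\ \text{ if }\alpha<2,\qquad
 \delta:=\eps^2\log(1/\eps)\ \text{ if }\alpha=2,\qquad
 \delta:=\eps^2\ \text{ if }\alpha>2,
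\end{equation}
and let $X^\eps$ be the piecewise linear path with $X^\eps_{k\delta}=x^{(k)}$.

Our main result, Theorem \ref{main}, says that $X^\eps$ converges in law in all three regimes. For $\alpha\le2$ the limit solves
\begin{equation}\label{SDE}
 dX_t=\bar a(X_t)\,dt+V(X_t)\diamond dU_t,\qquad dU_t=\kappa(X_{t-})^{1/\alpha}\,dL_t .
\end{equation}
Here $\bar a(x)=\int a(x,\cdot)\,d\mu_x$ and $V(x)=b(x,0)/(\gamma\beta(x,0))$. The number $\kappa(x)$ is the density at $0$ of the mass of $\mu_x$ that the right branch reinjects in one step. If $\alpha<2$, then $L$ is the centred stable process with L\'evy measure $\alpha s^{-1-\alpha}ds$ on $(0,\infty)$, and $\diamond$ denotes the Marcus integral
\[
 \int_0^tV(X)\diamond dU=\int_0^tV(X_{r-})\,dU_r+\sum_{r\le t}\big[e^{\Delta U_rV}X_{r-}-X_{r-}-V(X_{r-})\Delta U_r\big],
\]
with $e^{sV}$ the flow of $V$. If $\alpha=2$, then $L/\sqrt2$ is a Brownian motion and $\diamond$ is the Stratonovich integral. For $\alpha>2$ the limit is the diffusion with generator \eqref{diffusion}.

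\medskip
Equation \eqref{SDE} contains both a \textbf{forward jump} and a \textbf{Marcus jump}, for the following reason. When the fast variable is reinjected at a point $y$ close to $0$, a long \textbf{laminar phase} begins. During it, $y^{-\gamma}$ decreases by about $\gamma\beta(x,0)$ per step, while $x$ moves by about $\eps b(x,0)$. So the slow variable follows $V$ for the time $\eps y^{-\gamma}$, and this is a Marcus jump. The probability of such a reinjection, however, is determined before the phase starts. It depends on the state before the jump, as in a forward integral. Remark \ref{example} shows that the Marcus equation suggested by the uncoupled theory is in general not the limit.

\medskip
When the fast dynamics does not depend on $x$, deterministic homogenisation is well developed. Diffusion limits for non-uniformly hyperbolic fast dynamics were obtained by Gottwald and Melbourne \cite{GM} and by Kelly and Melbourne \cite{KM}. The papers \cite{KKM,CFKMZ} reach the full range $\gamma<1/2$ and let the fast map depend on $\eps$. For $\gamma\ge1/2$ the limit laws of Birkhoff sums are due to Gou\"ezel \cite{Gou}. Marcus limits for $\gamma>1/2$ and $b$ of product form were proved in \cite{GM} in special cases and by Chevyrev, Friz, Korepanov and Melbourne \cite{CFKM} in general. Chevyrev, Korepanov and Melbourne \cite{CKM} then introduced decorated paths to treat drivers with curved excursions. All these works first prove a limit theorem for an autonomous driver and then apply a continuous solution map. In \eqref{system} no autonomous driver exists.

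Removing the skew product assumption is a well-known problem of the subject. For fully coupled systems, limit theorems rest on uniform hyperbolicity of the fast dynamics, see Dolgopyat \cite{Dol}, Chernov and Dolgopyat \cite{CD}, and De Simoi and Liverani \cite{DL1,DL2}. These results do not apply to \eqref{system}, even after inducing: within a single laminar phase the slow variable can travel a macroscopic distance and change the map that governs the escape. To our knowledge, Theorem \ref{main} is the first homogenisation theorem for a fully coupled system with intermittent fast dynamics, in any of the three regimes.

\medskip
Our use of clocks for decorated paths follows the work of Becherer and Sun \cite{BS} on backward SDEs with discontinuous Young drivers, continued in \cite{BFS}. Their solutions, too, are not obtained from a pathwise solution map. They resolve each jump by solving the equation in fictitious time while the physical clock is stopped, and they lift the solution together with this clock to a decorated path. Convergence then follows from uniform conditional $p$-variation bounds and a doubly indexed approximation. The last step of our argument resembles this scheme. A laminar phase plays the role of an interval of fictitious time, and the second index is a threshold for the jumps instead of the index of a Picard iterate. Time-stretching itself is older, see \cite{KPP}.

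The main work is to control a laminar phase whose length may exceed $1/\eps$. We pose it as a forward--backward problem, in which $x$ runs forward from a curve and $y$ runs backward from its terminal value. Boundary value problems of this kind go back to Shilnikov \cite{Shi}. The key estimate is Lemma \ref{apriori}, which measures one direction of differentiation in $\ell^1$ and all others in $\ell^\infty$. It makes the standard pairs of \cite{Dol,DL1} available, although the expansion during a phase is only polynomial in its length. We then identify the limit by perturbed test functions, cf.\ \cite[Ch.~4.8]{EK}.

\medskip
Section 2 fixes the assumptions and notation. Section 3 solves the laminar phase, and Section 4 identifies the limiting generator. In Section 5 we lift the limit to a decorated path and prove convergence. Appendix A contains the estimates for the frozen transfer operators.

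\section{Preliminaries}
\textbf{Conventions:} A function is called \emph{smooth} if it is bounded together with all its derivatives. A \emph{test function} is a function $f\in C^\infty(\RR^d)$ whose gradient is smooth. Constants $C$ may change from line to line and do not depend on $\eps$, which is always taken sufficiently small. We write $A\asymp B$ if $A/B$ lies between two positive constants. Integrals without a specified measure are Lebesgue integrals over $[0,1]$. We write $Vf=Df\,V$ for a vector field $V$, and $\partial_i=\partial/\partial x^i$, with summation over a repeated coordinate index $i$.

\medskip\noindent
\textbf{Assumption A:} Let $\gamma\in(0,1)$. We require the following.
\begin{enumerate}[a)]
\item There are smooth functions $q:\RR^d\to(0,1)$, bounded away from $0$ and $1$, and $\beta:\RR^d\times[0,1]\to\RR$, with $\inf\beta>0$, such that $T_xq(x)=1$ and
\[
 T_xy=y+\beta(x,y)\,y^{1+\gamma},\qquad T_x'(y)\ge1\qquad\text{for }y\in[0,q(x)].
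\]
The inverse of this branch is denoted by $S_x$.
\item On $(q(x),1]$ we have $T_x=R_x^{-1}$, where $(x,z)\mapsto R_xz$ is smooth on $\RR^d\times[0,1]$, $R_x0=q(x)$, $R_x1=1$ and $0<\inf\partial_zR\le\lambda_0:=\sup\partial_zR<1$.
\item The functions $a,b:\RR^d\times[0,1]\to\RR^d$ are smooth, and $\int b(x,\cdot)\,d\mu_x=0$ for all $x$.
\item The point $x^{(0)}$ is fixed, and $y^{(0)}$ has a fixed absolutely continuous law.
\end{enumerate}
Assumption A is in force throughout. An example is the map that equals $y+\beta(x)y^{1+\gamma}$ until it reaches $1$ and is affine afterwards. We put
\[
 v(x):=b(x,0),\qquad \theta_0(x):=\gamma\beta(x,0),\qquad V:=v/\theta_0 .
\]

\noindent
\textbf{Scales:} We follow laminar phases up to the length $n_*:=\lfloor s_*/\eps\rfloor$, where $s_*:=\log\log(1/\eps)$ if $\alpha<2$ and $s_*:=1$ otherwise. In all three regimes,
\begin{equation}\label{tail}
 \eps^2\le\delta\le\eps,\qquad n_*^{-\alpha}+\eps n_*^{1-\alpha}=o(\delta).
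\end{equation}
Treating $j\le1/\eps$ and $j>1/\eps$ separately, one also finds for all $C,\eta>0$ a constant $C'$ with
\begin{equation}\label{growth}
 e^{C\eps j}\le C'j^{\eta},\qquad 1\le j\le n_* .
\end{equation}

\noindent
\textbf{Decorated paths:} Fix a horizon $t_*>0$. We only need decorated paths with continuous excursions. Such a path is a continuous curve $(c,\mathsf x):[0,1]\to[0,t_*]\times\RR^d$ whose \emph{clock} $c$ is non-decreasing and onto. Intervals on which $c$ is constant represent fictitious time. With $\|\cdot\|_p$ the $p$-variation seminorm, let
\[
 \dd_p\big((c^1,\mathsf x^1),(c^2,\mathsf x^2)\big):=\inf_\lambda\max\big\{\|c^1\circ\lambda-c^2\|_\infty,\ \|\mathsf x^1\circ\lambda-\mathsf x^2\|_\infty+\|\mathsf x^1\circ\lambda-\mathsf x^2\|_p\big\},
\]
where $\lambda$ ranges over the increasing bijections of $[0,1]$. For $p=\infty$ the last term is omitted. This is the metric of \cite{CKM}, written with clocks as in \cite[Sec.~4.1]{BS}. Thus $\dd_\infty$ is the Fr\'echet distance of curves. After identifying curves at distance zero, it defines a separable metric space, on which the $p$-variation is lower semicontinuous. For $1\le p_0<p$, interpolation gives
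\begin{equation}\label{interpolation}
 \dd_p\le\dd_\infty+(2\dd_\infty)^{1-p_0/p}\big(\|\mathsf x^1\|_{p_0}+\|\mathsf x^2\|_{p_0}\big)^{p_0/p}.
\end{equation}
The graph of $X^\eps$ over $[0,t_*]$ is a decorated path, denoted by $\mathbf X^\eps$.

\section{Well-posedness of the Laminar Phase}
A \emph{phase of length $n$} consists of $n-1$ steps of \eqref{system} with the left branch, followed by one step with the right branch. We label its points $(x_j,y_j)$ by the number $j$ of remaining steps. So the phase starts at $(x_n,y_n)$ and ends at $(x_0,z)$ for some $z\in(0,1]$. We first bound the backward equation for $y$ when the values of $x$ are given, and then close the loop by a contraction.

\subsection{Apriori Bound}
For $z\in[0,1]$ and arbitrary $x_1,x_2,\ldots\in\RR^d$, define
\[
 Y_j(z,x_1,\dots,x_j):=S_{x_j}\cdots S_{x_2}R_{x_1}z .
\]
For a direction $e\in\RR\times(\RR^d)^j$, let $|e|_1$ and $|e|_\infty$ be the sum and the maximum of the norms of its $j+1$ components.

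\begin{lemma}\label{apriori}
Uniformly in $j\ge1$ and in the arguments of $Y_j$,
\begin{enumerate}[a)]
\item $Y_j\asymp j^{-\alpha}$, $\ \partial_zY_j\asymp j^{-1-\alpha}$ and $\partial_zY_j\le\lambda_0$;
\item $|D^mY_j[e_1,\dots,e_m]|\le C_m\,j^{-1-\alpha}\,|e_1|_1|e_2|_\infty\cdots|e_m|_\infty$ for every $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $u=y^{-\gamma}$ the left branch is $u\mapsto u-\theta(x,u)$, where
\[
 \theta(x,u)=\int_0^1\gamma\beta\,(1+t\beta/u)^{-1-\gamma}dt,\qquad\beta=\beta(x,u^{-\alpha}).
\]
Hence $\theta\asymp1$ and, since $\alpha>1$,
\begin{equation}\label{symbol}
 \big|\partial_x^l\partial_u^m\big(\theta(x,u)-\theta_0(x)\big)\big|\le C_{l,m}u^{-1-m},\qquad u\ge1,\ l,m\ge0 .
\end{equation}
On the left branch, $1-\partial_u\theta=T_x'(y)(y/T_xy)^{1+\gamma}$ is bounded away from zero. The functions $u_j:=Y_j^{-\gamma}$ satisfy
\begin{equation}\label{recursion}
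 u_{j-1}=u_j-\theta(x_j,u_j),\qquad j\ge2,
\end{equation}
and $u_1\ge1$ is smooth with $-\partial_zu_1\asymp1$. Thus $u_j\asymp j$. All products of consecutive factors $1-\partial_u\theta(x_j,u_j)=1+O(j^{-2})$ therefore lie between two positive constants, so that $-\partial_zu_j\asymp1$. This proves the first two claims of a). The third follows from $S_x'\le1$.

For b), normalise $|e_i|_\infty=1$ for $i\ge2$. We show by induction over $m$ that
\begin{equation}\label{Du}
 |D^mu_j[e_1,\dots,e_m]|\le C_m|e_1|_1 .
\end{equation}
Since $u_j$ depends on only $j+1$ components, the induction hypothesis shows that its derivatives in directions taken from $e_2,\dots,e_m$ are $O(j)$. Differentiating \eqref{recursion} gives
\[
 (1-\partial_u\theta)\,D^mu_j[e_1,\dots,e_m]=D^mu_{j-1}[e_1,\dots,e_m]+E_j .
\]
Each term of $E_j$ is a derivative of $\theta$, of some order $l\ge0$ in $u$, multiplied by $l$ derivatives of $u_j$ of order less than $m$ and by the $x_j$-components of the remaining directions. If $e_1$ enters through its $x_j$-component $e_{1,j}$, the term is $O(|e_{1,j}|)$ by \eqref{symbol}. Otherwise $l\ge1$, and the term is $O(j^{-1-l}j^{l-1}|e_1|_1)=O(j^{-2}|e_1|_1)$. So $\sum_j|E_j|\le C|e_1|_1$, which proves \eqref{Du}. Finally, $Y_j=u_j^{-\alpha}$, and a term of $D^mY_j$ containing $l$ derivatives of $u_j$ is $O(j^{-\alpha-l}j^{l-1}|e_1|_1)$.
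\end{proof}

For frozen $x$ we introduce the inverse branches and their transfer operators,
\[
 \phi_{x,n}(z):=Y_n(z,x,\dots,x),\qquad P_{x,n}\psi:=\psi(\phi_{x,n})\,\phi_{x,n}' .
\]
By Lemma \ref{apriori}, $\partial_x^l\partial_z^m\phi_{x,n}$ is $O(n^{-\alpha})$ for $m=0$ and $O(n^{-1-\alpha})$ for $m\ge1$. Consequently,
\begin{equation}\label{Pn}
 \|\partial_x^lP_{x,n}\psi\|_{C^m}\le C_{l,m}\,n^{-1-\alpha}\|\psi\|_{C^{m+l}} .
\end{equation}

\subsection{Existence and Uniqueness}
For $K=(K_1,\dots,K_r)$, let $\cC(K)$ be the convex cone of all positive $\psi\in C^\infty([0,1])$ with $|\psi^{(m)}|\le K_m\psi$ for $1\le m\le r$. Its elements satisfy $\psi\ge e^{-K_1}\int\psi$ and $\|\psi\|_{C^r}\le C\int\psi$.

\begin{lemma}\label{cone}
Consider a family of $C^\infty$ maps $\phi:[0,1]\to[0,1]$ with $0<\phi'\le\lambda<1$ and $|\phi^{(m+1)}|\le C\phi'$ for $1\le m\le r$. If $K_1,\dots,K_r$ are successively chosen large enough, then each map $\psi\mapsto\psi(\phi)\phi'$ sends $\cC(K)$ into $\cC(\frac{1+\lambda}2K)$.
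\end{lemma}

\begin{proof}
By the chain rule, the $m$-th derivative of $\psi(\phi)\phi'$ is bounded by $(\lambda K_m+C')\psi(\phi)\phi'$, where $C'$ depends only on $C$, $m$ and $K_1,\dots,K_{m-1}$.
\end{proof}

\begin{definition}
Fix constants $K=(K_1,\dots,K_4)$ and $G_1,\dots,G_5$. A \textbf{standard pair} $\ell=(\xi,g,\rho)$ consists of a curve $y\mapsto\xi+\eps g(y)$ in $\RR^d$ and a probability density $\rho\in\cC(K)$, where $g\in C^\infty([0,1],\RR^d)$, $\int g\rho=0$ and $|g^{(m)}|\le G_m$ for $1\le m\le5$. It represents the law of $(\xi+\eps g(y),y)$ under $\rho(y)dy$.
\end{definition}

Note that $|g|\le G_1$. A phase of length $n$ which starts on the curve of $\ell$ and ends at height $z$ solves the forward--backward system
\begin{equation}\label{FB}
 x_n=\xi+\eps g(y_n),\qquad x_{j-1}=x_j+(\eps b+\delta a)(x_j,y_j),\qquad y_j=Y_j(z,x_1,\dots,x_j),
\end{equation}
for $1\le j\le n$. Conversely, every solution with $z>0$ is such a phase.

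\begin{theorem}[Existence, uniqueness and invariance]\label{phase}
The constants $K_m$ and $G_m$ can be chosen, as large as we wish, such that the following holds for small $\eps$. For every standard pair $\ell$, every $1\le n\le n_*$ and every $z\in[0,1]$, the system \eqref{FB} has a unique solution, and this solution is $C^\infty$ in $z$. Put
\[
 \phi_n(z):=y_n,\quad r_n:=\rho(\phi_n)\phi_n',\quad p_n:=\int r_n,\quad \rho_n:=\frac{r_n}{p_n},\quad \xi_n:=\int x_0\rho_n,\quad g_n:=\frac{x_0-\xi_n}\eps .
\]
Then, uniformly in $\ell$, $n$ and $z$,
\begin{enumerate}[a)]
\item $\phi_n'>0$, $\phi_1(1)=1$, $\phi_n(1)=\phi_{n-1}(0)$ for $n\ge2$, and $\ell_n:=(\xi_n,g_n,\rho_n)$ is a standard pair;
\item $|x_j-\xi|\le C\eps n$ and $|y_j-\phi_{\xi,j}(z)|\le C\eps n\,j^{-\alpha}$;
\item $\|r_n\|_{C^4}\le Cn^{-1-\alpha}$ and $\|r_n-P_{\xi,n}\rho\|_{C^3}\le C\eps n^{-\alpha}$;
\item $|x_{n-k}-e^{\eps kv}\xi|\le C(\eps+\delta k)e^{C\eps k}$ for $0\le k\le n$.
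\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Contraction:} Given $(x_1,\dots,x_n)$, compute $y_1,\dots,y_n$ from the last equation of \eqref{FB}. Then solve the first two equations with these $y_j$ to obtain a new vector $(x_1,\dots,x_n)$. By Lemma \ref{apriori}, $y_j$ has Lipschitz constant $Cj^{-\alpha}$ for the maximum norm. By Gronwall's inequality, the whole map has Lipschitz constant at most $C(1+G_1)\eps e^{Cs_*}\sum_jj^{-\alpha}$, which is less than $1/2$ for small $\eps$. So it has a unique fixed point, which is $C^\infty$ in $z$ by the implicit function theorem.

For $z=1$ we have $y_1=1$ and, if $n\ge2$, also $y_2=q(x_2)=R_{x_2}0$. Shifting the index by one then gives a solution for $n-1$ and $z=0$. Uniqueness yields $\phi_n(1)=\phi_{n-1}(0)$.

\smallskip
\textbf{Invariance:} Let $\alpha':=(1+\alpha)/2\in(1,\alpha)$. We prove by induction over $m=1,\dots,5$ that
\begin{equation}\label{Dx}
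 |\partial_z^mx_j|\le C\eps(j+1)^{-\alpha'}\quad(0\le j\le n),\qquad |\partial_z^my_j|\le Cj^{-1-\alpha}\quad(1\le j\le n).
\end{equation}
Fix $z$ and put $A:=\sum_{j=1}^n|\partial_z^mx_j|$. Lemma \ref{apriori} and the induction hypothesis give $|\partial_z^my_j|\le C(1+A)j^{-1-\alpha}$. Now differentiate $(\eps b+\delta a)(x_j,y_j)$ $m$ times. Apart from the term with $\partial_z^mx_j$, each term contains a derivative of $y_j$ or at least two lower derivatives of $x_j$. As $2\alpha'=1+\alpha$, we get
\begin{align*}
 |\partial_z^mx_{j-1}|&\le(1+C_0\eps)|\partial_z^mx_j|+C\eps(1+A)j^{-1-\alpha},\\
 |\partial_z^mx_n|&\le\eps G_m|\phi_n'|^m+C\eps(1+A)n^{-1-\alpha}.
\end{align*}
Here $C_0$ depends only on $a$ and $b$, while $C$ may depend on $G_1,\dots,G_{m-1}$ but not on $G_m$. Iterating and using \eqref{growth}, we obtain
\begin{equation}\label{Dx2}
 |\partial_z^mx_j|\le\eps G_me^{C_0\eps n}|\phi_n'|^m+C\eps(1+A)(j+1)^{-\alpha'} .
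\end{equation}
The first term is at most $CG_m\eps(1+A)n^{-1-\alpha'}$. Summing over $j$ gives $A\le C(1+G_m)\eps(1+A)$. Hence $A\le1$ for small $\eps$, and \eqref{Dx} follows.

In particular $\sum_j|\partial_z^mx_j|\le C\eps$. By Lemma \ref{apriori} b), this implies
\begin{equation}\label{Dphi}
 \phi_n^{(m)}(z)=(\partial_z^mY_n)(z,x_1,\dots,x_n)+O(\eps n^{-1-\alpha}),\qquad1\le m\le5 .
\end{equation}
So $\phi_n'\asymp n^{-1-\alpha}$ and $|\phi_n^{(m)}|\le C\phi_n'$. Moreover, $e^{C_0\eps n}\phi_n'\le\lambda:=(1+\lambda_0)/2$ for small $\eps$. For $n\le\eps^{-1/2}$ this follows from $\partial_zY_n\le\lambda_0$, and for larger $n$ from \eqref{growth}. Thus \eqref{Dx2} with $j=0$ gives $|g_n^{(m)}|\le\lambda G_m+2C$. This is at most $G_m$ if $G_1,\dots,G_5$ are successively chosen large. Choosing $K$ by Lemma \ref{cone}, we get $r_n\in\cC(K)$. This proves a) and the first bound in c).

\smallskip
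\textbf{Comparison:} The first bound in b) is immediate, and the second follows from it by Lemma \ref{apriori}. In \eqref{Dphi} we may replace all $x_j$ by $\xi$ at a cost $O(n^{-1-\alpha}\eps n)$; here we apply Lemma \ref{apriori} b) with $e_1$ the $z$-direction. Together with b), this gives the second bound in c). Finally, the step from $x_j$ to $x_{j-1}$ differs from the map $e^{\eps v}$ by $O(\eps y_j+\delta)$, and $\sum_jy_j\le C$. Gronwall's inequality gives d).
\end{proof}

By a), the phases of length at most $n_*$ account for all of $\ell$ except the mass
\[
 p_\infty:=\int_0^{\phi_{n_*}(0)}\rho\le Cn_*^{-\alpha}=o(\delta).
\]
Given that the first phase has length $n\le n_*$, its endpoint has the law $\ell_n$. We therefore consider the Markov chain on standard pairs that moves from $\ell$ to $\ell_n$ with probability $p_n$ and stays at $\ell$ with probability $p_\infty$. Its generator is
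\[
 \cA\Phi(\ell):=\sum_{n\le n_*}p_n\big(\Phi(\ell_n)-\Phi(\ell)\big).
\]

\section{Identification of the Generator}
In this section we show that, after a small correction of the test function, $\delta^{-1}\cA$ converges to an operator acting on $\xi$ alone.

\subsection{The Frozen System}
For frozen $x$, let $\tau_x(y)$ be the length of the phase starting at $y$. The induced map $\hat T_x:=T_x^{\tau_x}$ has inverse branches $\phi_{x,n}$ and transfer operator $P_x:=\sum_nP_{x,n}$. For a smooth function $F(x,y)$, put $\hat F_x:=\sum_{k<\tau_x}F(x,T_x^k\,\cdot)$. The next lemma is proved in Appendix A. It is a form of linear response by inducing, cf.\ \cite{BaSa,Kor}.

\begin{lemma}\label{frozen}
There are probability densities $h_x=P_xh_x$, smooth in $(x,y)$ and bounded away from zero, and linear operators $\cR_x$ on $C^\infty([0,1])$ such that, for $l\ge0$ and $m\ge1$,
\[
 \cR_x(\psi-P_x\psi)=\psi-h_x\int\psi,\qquad\|\partial_x^l\cR_x\psi\|_{C^m}\le C_{l,m}\|\psi\|_{C^{m+l}} .
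\]
For smooth $F$ we also have $|\partial_x^l\int\hat F_x\psi|\le C_l\|\psi\|_{C^l}$.
\end{lemma}

With $\bar\tau(x):=\int\tau_xh_x\ge1$, the usual formula for induced maps gives $\int F(x,\cdot)\,d\mu_x=\int\hat F_xh_x/\bar\tau(x)$. The image under $T_x$ of the restriction of $\mu_x$ to $(q(x),1]$ therefore has density $h_x/\bar\tau(x)$, and
\[
 \kappa(x)=h_x(0)/\bar\tau(x).
\]
In particular, $\bar\tau$, $\bar a$ and $\kappa$ are smooth, and $\inf\kappa>0$. For a test function $f$, define the \emph{corrector} $\chi_x(\psi):=Df(x)\int\hat b_x\,\cR_x\psi$. Since $\int\hat b_xh_x=0$, it satisfies
\begin{equation}\label{poisson}
 \chi_x(\psi)=Df(x)\int\hat b_x\psi+\chi_x(P_x\psi),\qquad|\partial_x^l\chi_x(\psi)|\le C_l\|\psi\|_{C^{l+1}} .
\end{equation}
In expressions such as $\partial_i\chi_x(\psi)$ or $\partial_iP_{x,n}\psi$, the argument $\psi$ is always held fixed.

\subsection{The Limiting Generator}
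For a test function $f$ we define linear functionals $\Xi_x$ and put
\[
 \cL f(x):=\Xi_x(h_x)/\bar\tau(x).
\]

\noindent\textbf{Case $\alpha\le2$:} Let $\Xi_x(\psi):=Df(x)\int\hat a_x\psi+\psi(0)\,\cJ f(x)$. Here $\cJ f:=V(Vf)$ if $\alpha=2$, and for $\alpha<2$,
\[
 \cJ f(x):=\int_0^\infty\big(Vf(e^{sV}x)-Vf(x)\big)\frac{ds}{s^\alpha}
 =\int_0^\infty\big(f(e^{sV}x)-f(x)-sVf(x)\big)\frac{\alpha\,ds}{s^{1+\alpha}} .
\]
The function $\cJ f$ is bounded and uniformly continuous. We get $\cL f=Df\,\bar a+\kappa\,\cJ f$, which is the generator of \eqref{SDE}.

\medskip
\noindent\textbf{Case $\alpha>2$:} Suppressing $x$, write $P_n=P_{x,n}$ and $B_n:=\sum_{j=1}^nb(x,\phi_{x,j})$. For $j\le n$, let
\begin{align*}
 \dot y_{n,j}&:=DY_j(z,x,\dots,x)[(0,B_n-B_1,\dots,B_n-B_j)],\qquad \dot P_n\psi:=\big(\psi(\phi_{x,n})\,\dot y_{n,n}\big)',\\
 \dot B_n&:=\sum_{j=1}^n\Big(a(x,\phi_{x,j})+\partial_xb(x,\phi_{x,j})(B_n-B_j)+\partial_yb(x,\phi_{x,j})\,\dot y_{n,j}\Big).
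\end{align*}
These are the derivatives at $\eps=0$ of $y_j$, of $\psi(\phi_n)\phi_n'$ and of $(x_0-x_n)/\eps$ for the system \eqref{FB} with $\xi=x$ and $g=0$. By Lemma \ref{apriori}, $\dot y_{n,j}=O(nj^{-\alpha})$, and the $z$-derivatives of $\dot y_{n,n}$ are $O(n^{-\alpha})$. Hence $\dot B_n=O(n^2)$ and $\|\dot P_n\psi\|_{C^m}\le Cn^{-\alpha}\|\psi\|_{C^{m+1}}$. The same bounds hold after differentiation in $x$, each such differentiation costing one more derivative of $\psi$. Define
\begin{equation}\label{Xi}
\begin{split}
 \Xi_x(\psi):=\sum_{n\ge1}\Big\{&\int\Big(\tfrac12D^2f(x)[B_n,B_n]+Df(x)\dot B_n\Big)P_n\psi+Df(x)\int B_n\dot P_n\psi\\
 &+\chi_x(\dot P_n\psi)+\partial_i\chi_x(B_n^iP_n\psi)\Big\}.
\end{split}
\end{equation}
The $n$-th term and its $x$-derivatives are $O(n^{1-\alpha})$, which is summable. Therefore
\begin{equation}\label{diffusion}
 \cL f=Df\,\tilde a+\tfrac12\operatorname{tr}(\Sigma D^2f)
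\end{equation}
with smooth coefficients. The components of $\tilde a$ are obtained by inserting the coordinate functions for $f$ in \eqref{Xi}. Collecting the second derivatives of $f$ gives the Green--Kubo formula
\[
 \bar\tau(x)\Sigma(x)=\int\hat b_x\otimes\hat b_x\,h_x+\sum_{k\ge1}\int\big(\hat b_x\otimes(\hat b_x\circ\hat T_x^k)+(\hat b_x\circ\hat T_x^k)\otimes\hat b_x\big)h_x .
\]
As a limit of covariance matrices, $\Sigma(x)$ is positive semidefinite.

\medskip
In both cases there is a modulus of continuity $\varpi$ such that
\begin{equation}\label{Xireg}
 |\Xi_x(\psi)|\le C\|\psi\|_{C^2},\qquad|\Xi_x(\psi)-\Xi_{x'}(\psi)|\le\varpi(|x-x'|)\,\|\psi\|_{C^3}.
\end{equation}

\subsection{Perturbed Test Functions}
\begin{proposition}\label{generator}
For every test function $f$ there are functions $f^\eps$ on the standard pairs such that, uniformly in $\ell=(\xi,g,\rho)$,
\[
 f^\eps(\ell)=f(\xi)+O(\eps),\qquad\cA f^\eps(\ell)=\delta\,\bar\tau(\xi)\cL f(\xi)+o(\delta).
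\]
\end{proposition}

\begin{proof}
All error terms below are uniform in $\ell$. The main step is to show that
\begin{equation}\label{claim}
 \cA\Phi(\ell)=\delta\,\Xi_\xi(\rho)+o(\delta)\quad\text{for}\quad
 \Phi(\ell):=\int f(\xi+\eps g)\rho+\eps\chi_\xi(\rho)+\eps^2\partial_i\chi_\xi(g^i\rho).
\end{equation}
A change of variables gives $\sum_{n\le n_*}\int f(x_n)r_n=(1-p_\infty)\int f(\xi+\eps g)\rho+O(\eps p_\infty)$. Combining this with \eqref{poisson}, \eqref{Pn} and \eqref{tail}, we find
\begin{equation}\label{split}
 \cA\Phi(\ell)=I+\sum_{n\le n_*}M_n-\eps^2\partial_i\chi_\xi(g^i\rho)+o(\delta),
\end{equation}
where
\begin{align*}
 I&:=\sum_{n\le n_*}\int\big(f(x_0)-f(x_n)\big)r_n-\eps Df(\xi)\int\hat b_\xi\rho,\\
 M_n&:=\eps\chi_{\xi_n}(r_n)-\eps\chi_\xi(P_{\xi,n}\rho)+\eps^2\partial_i\chi_{\xi_n}(g_n^ir_n).
\end{align*}
Since $|\xi_n-\xi|\le C\eps n$, Theorem \ref{phase} c) and \eqref{poisson} give $|M_n|\le C\eps^2n^{-\alpha}$.

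\medskip
\textbf{Proof of \eqref{claim} for $\alpha\le2$:} Here $\eps^2=o(\delta)$, so only $I$ contributes to \eqref{split}. With $F(x,y):=Df(x)(b(x,y)-b(x,0))$,
\[
 f(x_0)-f(x_n)=\sum_{j=1}^n\Big(\eps\,vf(x_j)+\eps F(x_j,y_j)+\delta Df(x_j)a(x_j,y_j)\Big)+O(\eps^2n).
\]
The remainder contributes $O(\eps^2)$ to $I$. By Theorem \ref{phase} b) and c), the terms with $a$ contribute
\[
 \delta Df(\xi)\int\hat a_\xi\rho+O\Big(\delta\sum_n\min\{\eps n,1\}\,n^{-\alpha}\Big)=\delta Df(\xi)\int\hat a_\xi\rho+o(\delta).
\]
Since $|F|+|\partial_xF|\le Cy$, the sum $\sum_jF(x_j,y_j)$ is bounded and differs from $\sum_jF(\xi,\phi_{\xi,j})$ by $O(\eps n)$. So the terms with $F$ contribute $\eps\int\hat F_\xi\rho+o(\delta)$. This cancels the second summand in
\[
 \eps Df(\xi)\int\hat b_\xi\rho=\eps\,vf(\xi)\int\tau_\xi\rho+\eps\int\hat F_\xi\rho .
\]

It remains to treat the terms with $vf$. Put $\omega_k:=(\eps\log(2k)+\delta k)e^{C\eps k}$ with a sufficiently large $C$. By \eqref{growth} with $\eta=(\alpha-1)/2$,
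\begin{equation}\label{omega}
 \eps\sum_{k=1}^{n_*}k^{-\alpha}\omega_k\le C\eps^2+C\delta\,\eps n_*^{1-\eta}=o(\delta).
\end{equation}
Let $Q_k:=\int_0^{\phi_k(0)}\rho$ and $Q_k^0:=\int_0^{\phi_{\xi,k}(0)}\rho$. These are the probabilities that the coupled and the frozen phase last longer than $k$ steps, and both are $O(k^{-\alpha})$. We sum over the number $k=n-j$ of elapsed steps and use Theorem \ref{phase} d), \eqref{omega} and \eqref{tail}. This gives
\begin{equation}\label{I}
 I=\delta Df(\xi)\int\hat a_\xi\rho+\eps\sum_{k=1}^{n_*-1}\Big(vf(e^{\eps kv}\xi)\,Q_k-vf(\xi)\,Q_k^0\Big)+o(\delta).
\end{equation}

We next compare $Q_k$ with $Q_k^0$; this is where the feedback enters. Define
\[
 s(t):=\int_0^t\theta_0(e^{rv}\xi)\,dr,\qquad m(t):=\frac{s(t)}{t\,\theta_0(\xi)},\qquad H(t):=vf(e^{tv}\xi)\,m(t)^{-\alpha}-vf(\xi).
\]
Then $m\asymp1$ and $|m(t)-1|+|H(t)|\le C\min\{t,1\}$. The first two derivatives of $H$ are bounded on compact intervals, uniformly in $\xi$. Consider \eqref{FB} with $n=k$ and $z=0$, and put $t=\eps k$, $u_j=y_j^{-\gamma}$ and $u_j^0=\phi_{\xi,j}(0)^{-\gamma}$. By Theorem \ref{phase} b), $|x_j-\xi|\le Ct$ and $|u_j-u_j^0|\le Cjt$. Summing \eqref{recursion}, and using first \eqref{symbol} and then Theorem \ref{phase} d), we get
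\[
 u_k-u_k^0=\sum_{j=1}^k\big(\theta_0(x_j)-\theta_0(\xi)\big)+O(t\log(2k))=k\theta_0(\xi)\big(m(t)-1\big)+O(k\omega_k).
\]
Similarly, $u_k^0=k\theta_0(\xi)+O(\log(2k))$. Hence $u_k/u_k^0=m(t)+O(\omega_k)$, and this ratio is $\asymp1$. The averages of $\rho$ over $[0,\phi_k(0)]$ and $[0,\phi_{\xi,k}(0)]$ differ by $O(tk^{-\alpha})=O(\eps)$, and the second equals $\rho(0)+O(k^{-\alpha})$. It follows that
\[
 \frac{Q_k}{Q_k^0}=m(t)^{-\alpha}+O(\omega_k),\qquad Q_k^0=\frac{\rho(0)}{(k\theta_0(\xi))^{\alpha}}\Big(1+O\Big(\frac{\log(2k)}k\Big)\Big).
\]
By \eqref{omega} and $|H(t)|\le Ct$, the middle term of \eqref{I} equals
\begin{equation}\label{riemann}
 \rho(0)\,\eps\sum_{k=1}^{n_*-1}(k\theta_0(\xi))^{-\alpha}H(\eps k)+o(\delta).
\end{equation}

If $\alpha=2$, then $n_*=\lfloor1/\eps\rfloor$ and $H(t)=H'(0)t+O(t^2)$, where
\[
 H'(0)=\Big(v(vf)-\frac{v\theta_0}{\theta_0}\,vf\Big)(\xi)=\theta_0(\xi)^2\,V(Vf)(\xi).
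\]
So \eqref{riemann} equals $\delta\rho(0)\cJ f(\xi)+o(\delta)$. If $\alpha<2$, then $\eps n_*\to\infty$, and convergence of Riemann sums shows that \eqref{riemann} equals $\delta\rho(0)\int_0^\infty(t\theta_0(\xi))^{-\alpha}H(t)\,dt+o(\delta)$. Since $e^{tv}\xi=e^{s(t)V}\xi$, the part of this integral over $[t_0,\infty)$ is
\[
 \int_{s(t_0)}^\infty Vf(e^{sV}\xi)\frac{ds}{s^\alpha}-\int_{t_0\theta_0(\xi)}^\infty Vf(\xi)\frac{ds}{s^\alpha}.
\]
The lower limits differ by $O(t_0^2)$, so making them equal costs $O(t_0^{2-\alpha})$. As $t_0\to0$, the expression tends to $\cJ f(\xi)$. This proves \eqref{claim} for $\alpha\le2$.

\medskip
\textbf{Proof of \eqref{claim} for $\alpha>2$:} All frozen quantities and all derivatives of $f$ are now evaluated at $\xi$. By \eqref{tail}, we have $I=\sum_{n\le n_*}I_n+o(\eps^2)$, where
\[
 I_n:=\int\big(f(x_0)-f(x_n)\big)r_n-\eps Df\int B_nP_n\rho .
\]
Theorem \ref{phase} b) gives $f(x_0)-f(x_n)=\eps Df\,B_n+O(\eps^2n^2)$. With part c), we get $|I_n|+|M_n|\le C\eps^2n^{1-\alpha}$. This bound is summable, so it suffices to expand each term for fixed $n$.

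The solution of \eqref{FB} also solves the system with $g$ replaced by $0$ and $\xi$ replaced by $\xi+\eps g(y_n)$. Writing $\tilde g:=g(\phi_{\xi,n})$, Taylor's formula in $\eps$ therefore gives, in $C^2([0,1])$,
\[
 \phi_n=\phi_{\xi,n}+\eps\big(\dot y_{n,n}+\tilde g^i\partial_i\phi_{\xi,n}\big)+O_n(\eps^2),\qquad
 \frac{x_0-x_n}\eps=B_n+\eps\big(\dot B_n+\tilde g^i\partial_iB_n\big)+O_n(\eps^2).
\]
As $r_n$ is the $z$-derivative of $\int_0^{\phi_n}\rho$, we deduce that $r_n=P_n\rho+\eps\psi_n+O_n(\eps^2)$ in $C^1$, where $\psi_n:=\dot P_n\rho+\partial_iP_n(g^i\rho)$. We also have $(\xi_n-\xi)/\eps+g_n=\tilde g+B_n+O_n(\eps)$ in $C^2$. Hence, up to errors $O_n(\eps)$,
\begin{align*}
 \eps^{-2}I_n&=\int\Big(D^2f[\tilde g+\tfrac12B_n,B_n]+Df\big(\dot B_n+\tilde g^i\partial_iB_n\big)\Big)P_n\rho+Df\int B_n\psi_n,\\
 \eps^{-2}M_n&=\chi_\xi(\psi_n)+\partial_i\chi_\xi\big((\tilde g^i+B_n^i)P_n\rho\big).
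\end{align*}
The terms without $g$ sum to $\Xi_\xi(\rho)$. Because $\tilde g^iP_n\rho=P_n(g^i\rho)$, the terms with $g$ sum to
\[
 \frac{\partial}{\partial x^i}\Big|_{x=\xi}\Big(Df(x)\int\hat b_x\,g^i\rho+\chi_x\big(P_x(g^i\rho)\big)\Big).
\]
By \eqref{poisson}, this equals $\partial_i\chi_\xi(g^i\rho)$ and cancels the third term of \eqref{split}. So \eqref{claim} holds.

\medskip
\textbf{Averaging:} Put $\Psi(\ell):=\Xi_\xi(\cR_\xi\rho)$, which is bounded. Then $p_n\Psi(\ell_n)=\Xi_{\xi_n}(\cR_{\xi_n}r_n)=O(n^{-1-\alpha})$. For fixed $n$, this differs from $\Xi_\xi(\cR_\xi P_{\xi,n}\rho)$ by $o(1)$, by \eqref{Xireg}, Lemma \ref{frozen} and Theorem \ref{phase} c). Thus
\[
 \cA\Psi(\ell)=\Xi_\xi\big(\cR_\xi(P_\xi\rho-\rho)\big)+o(1)=\Xi_\xi(h_\xi)-\Xi_\xi(\rho)+o(1).
\]
The function $f^\eps:=\Phi+\delta\Psi$ has the required properties.
\end{proof}

\section{Convergence of the Slow Variable}
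We first construct the limit and its lift. We then prove a $p$-variation bound for the chain of standard pairs and deduce the main theorem.

\subsection{Limit Process as Decorated Path}
\begin{lemma}\label{wellposed}
The martingale problems for $\cL$ and $\bar\tau\cL$ on $C_c^\infty(\RR^d)$ are well posed.
\end{lemma}

\begin{proof}
The two operators have the same form, so we only consider $\cL$. For $\alpha\ge2$ it is a diffusion operator with smooth coefficients. A positive semidefinite matrix with bounded second derivatives has a Lipschitz square root \cite[Thm.~5.2.3]{SV}, so $\cL$ belongs to an SDE with Lipschitz coefficients.

For $\alpha<2$, a jump of $L$ of size $s$ moves the solution of \eqref{SDE} from $x$ to $e^{s\kappa(x)^{1/\alpha}V}x$. For $s\le1$, the displacement is $s\kappa^{1/\alpha}V+O(s^2)$ in the $C^1$ norm. So the drift and the small jumps satisfy the usual Lipschitz conditions, and the finitely many larger jumps are added by interlacing \cite[Thm.~6.2.9]{App}.

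In both cases the SDE has a unique strong solution. By \cite{Kur}, every solution of the martingale problem is a weak solution of the SDE.
\end{proof}

Let $X$ be the process with generator $\cL$ started at $x^{(0)}$. For $\alpha\ge2$, let $\mathbf X$ be its graph over $[0,t_*]$. For $\alpha<2$, realise $X$ by \eqref{SDE} and insert intervals of summable lengths at the jump times of $U$. On the interval inserted at $t$, stop the clock and run through the arc
\[
 s\mapsto e^{sV}X_{t-},\qquad0\le s\le\Delta U_t .
\]
This arc ends at $X_t$ and has length at most $C\Delta U_t$. So the resulting curve $\mathbf X$ is continuous, and it is a decorated path.

\subsection{Convergence of the Lifted Paths}
Let $\ell(k)$ be the chain with generator $\cA$, and let $\xi(k)$ be its first component. Let $n(k)$ be the length of the phase that leads to $\ell(k+1)$, with $n(k):=0$ if the event of probability $p_\infty$ occurs. The next bound is uniform in the initial pair. By the Markov property it is thus a conditional bound, like the apriori bound in \cite{BS}.

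\begin{lemma}\label{pvar}
For $p>\min\{\alpha,2\}$ and $t>0$, uniformly in $\eps$ and $\ell(0)$,
\[
 \EE\bigg[\big\|(\xi(k))_{k\le t/\delta}\big\|_p+\Big(\sum_{k\le t/\delta}(\eps n(k))^p\Big)^{1/p}\bigg]\le C .
\]
\end{lemma}

\begin{proof}
If $\alpha<2$, we may assume $p<2$. Put $p':=\min\{p,2\}$. Since $p_n\le Cn^{-1-\alpha}$, the conditional expectation $\EE_k$ given the first $k$ steps satisfies
\begin{equation}\label{moments}
 \EE_k\big[(\eps n(k))^{p'};\,\eps n(k)\le1\big]+\EE_k\big[\eps n(k);\,\eps n(k)>1\big]\le C\delta .
\end{equation}
This bounds the second term. For the first, apply Proposition \ref{generator} to a coordinate function $f$ and put $Z_k:=f^\eps(\ell(k))$. The increments $\Delta Z_k:=Z_{k+1}-Z_k$ satisfy $|\Delta Z_k|\le C\eps n(k)$ and $|\EE_k\Delta Z_k|\le C\delta$. Let $N$ be the martingale obtained by centring the increments $\Delta Z_k1_{\{\eps n(k)\le1\}}$. By \eqref{moments}, the expected total variation of $Z-N$ is bounded, and so is $\sum_k\EE|\Delta N_k|^{p'}$. L\'epingle's inequality \cite{Lep,PX} states that
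\[
 \EE\|N\|_p^{p'}\le C_p\sum_k\EE|\Delta N_k|^{p'}\qquad\text{for }p\in(1,2)\cup(2,\infty).
\]
Hence $\EE\|Z\|_p\le C$. Finally, $\|Z-f(\xi(\cdot))\|_p^p\le C\eps^p/\delta\le C$.
\end{proof}

\begin{theorem}[Homogenisation]\label{main}
Let Assumption A hold and let $\delta$ be given by \eqref{delta}. For every $t_*>0$, the decorated paths $\mathbf X^\eps$ converge in law to $\mathbf X$ with respect to $\dd_\infty$ as $\eps\to0$. Moreover, along any sequence $\eps\to0$ they can be realised on one probability space such that
\[
 \dd_p(\mathbf X^\eps,\mathbf X)\to0\quad\text{in probability, for every }p>\min\{\alpha,2\}.
\]
In particular, the finite-dimensional distributions of $X^\eps$ converge to those of $X$. For $\alpha\ge2$, the convergence in law holds in $C([0,t_*],\RR^d)$.
\end{theorem}

\begin{proof}
It suffices to prove convergence in law for $\dd_\infty$ and tightness of $\|\mathbf X^\eps\|_p$, as $\eps\to0$, for every $p>\min\{\alpha,2\}$. The statement on $\dd_p$ then follows from Skorokhod's representation theorem, lower semicontinuity of the $p$-variation and \eqref{interpolation}. The last two statements hold because $X$ has no fixed time of discontinuity, and is continuous if $\alpha\ge2$.

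Both properties are preserved under approximation of the law of $y^{(0)}$ in total variation. So we may assume that this law has a smooth positive density $\rho$. Taking $K$ large, $\ell(0):=(x^{(0)},0,\rho)$ is a standard pair.

\smallskip
\textbf{Adding the clock and the driver:} We append two coordinates $c$ and $U$ to $x$. They start at $0$, no coefficient depends on them, and their own coefficients are
\begin{equation}\label{extra}
 a^c=1,\quad b^c=0,\qquad a^U=0,\quad b^U(x,y)=\theta_0(x)\Big(1-\frac{y}{\int y'\mu_x(dy')}\Big).
\end{equation}
The denominator is smooth by Lemma \ref{frozen}, and it is at least $q(x)/\bar\tau(x)$. So Assumption A persists. We have $V^c=0$ and $V^U=1$. For the extended generator $\cL$, the coordinate $c$ is physical time, and for $\alpha<2$ the coordinate $U$ is the driver in \eqref{SDE}. From now on we work with curves in $\RR^{d+2}$ and their Fr\'echet distance.

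\smallskip
\textbf{The induced process:} Put $\hat X^\eps_t:=\xi(\lfloor t/\delta\rfloor)$, and let $f\in C_c^\infty$. By Proposition \ref{generator}, the process
\[
 f(\hat X^\eps_t)-\int_0^t(\bar\tau\cL f)(\hat X^\eps_r)\,dr
\]
differs from a martingale by $o(1)$, uniformly on bounded time intervals and over all realisations. Apply this to $f$ and $f^2$. For bounded stopping times $\sigma\le\sigma'\le\sigma+\eta$ we obtain
\[
 \EE|f(\hat X^\eps_{\sigma'})-f(\hat X^\eps_\sigma)|^2\le C\eta+o(1).
\]
By Aldous' criterion \cite[Thm.~16.10]{Bil}, the processes $f(\hat X^\eps)$ are tight in the $J_1$ topology. Lemma \ref{pvar} gives compact containment, so $\hat X^\eps$ is tight by \cite[Thm.~3.9.1]{EK}. Every limit point solves the martingale problem for $\bar\tau\cL$. By Lemma \ref{wellposed}, $\hat X^\eps$ converges in law in $J_1$ to its solution $\hat X$. We restrict these processes to $[0,t_1]$, where $t_1:=t_*+1$, and let $\hat{\mathbf X}$ be the curve obtained from $\hat X$ by filling the jumps with their arcs.

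\smallskip
\textbf{Coupling with the orbit:} Let $\Gamma^\eps$ be the polygonal curve traced by the extended slow variable during the first $\lfloor t_1/\delta\rfloor$ phases. By Theorem \ref{phase}, we can couple the orbit with the chain until the first phase longer than $n_*$. The probability that such a phase occurs among the phases considered is at most $Cn_*^{-\alpha}/\delta=o(1)$, and we discard this event. Then phase number $k$ has length $n(k)$, starts within $C\eps$ of $\xi(k)$, ends within $C\eps$ of $\xi(k+1)$, and has total variation at most $C\eps n(k)$.

In any partition, each phase contains an endpoint of at most two increments that connect different phases. Therefore
\[
 \|\Gamma^\eps\|_p^p\le C\big\|(\xi(k))_{k\le t_1/\delta}\big\|_p^p+C\sum_{k\le t_1/\delta}(\eps n(k))^p .
\]
Every phase has at least one step, so $\mathbf X^\eps$ is a projection of an initial piece of $\Gamma^\eps$. Lemma \ref{pvar} now gives the tightness of $\|\mathbf X^\eps\|_p$.

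\smallskip
\textbf{Doubly indexed approximation:} Let $\alpha<2$ and $\eta>0$. For a c\`adl\`ag path $w$ in $\RR^{d+2}$, define a continuous curve $\Gamma_\eta(w)$ as follows. Fill each jump with $\Delta w^U_t>\eta$ by the arc $e^{sV}w_{t-}$, $0\le s\le\Delta w^U_t$, followed by the segment to $w_t$. Fill every other jump by a segment.

The map $\Gamma_\eta$ is $J_1$-continuous at every $w$ whose $U$-coordinate has no jump of size $\eta$. Indeed, the endpoints of the finitely many large jumps converge, hence so do their arcs. Between these jumps, $J_1$ convergence implies strong $M_1$ convergence \cite[Ch.~12]{Whi}, that is, Fr\'echet convergence of the linearly completed graphs. The jump measure of $\hat X^U$ has no atoms. So for fixed $\eta$, the curves $\Gamma_\eta(\hat X^\eps)$ converge in law to $\Gamma_\eta(\hat X)$.

The distance between $\Gamma_\eta(\hat X)$ and $\hat{\mathbf X}$ is at most $C\eta$. We claim that the distance between $\Gamma_\eta(\hat X^\eps)$ and $\Gamma^\eps$ is at most $C\eta+o(1)$. Note that $(\eps+\delta n_*)e^{C\eps n_*}\to0$. By Theorem \ref{phase} d), phase number $k$ therefore follows an arc $e^{sV}\xi(k)$, $0\le s\le s_k$, up to reparametrisation and an error $o(1)$ that is uniform in $k$. Since $V^U=1$, we have $s_k=\xi^U(k+1)-\xi^U(k)+o(1)$. Matching the two curves phase by phase proves the claim. Letting first $\eps\to0$ and then $\eta\to0$, we conclude from \cite[Thm.~3.2]{Bil} that $\Gamma^\eps$ converges in law to $\hat{\mathbf X}$.

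The same conclusion holds for $\alpha\ge2$. In that case $\hat X$ is continuous, and the probability that some $\eps n(k)$ exceeds $\eta$ is at most $C\delta^{-1}(\eps/\eta)^\alpha=o(1)$.

\smallskip
\textbf{Return to physical time:} The clock of $\hat X$ is $\hat X^c_t=\int_0^t\bar\tau(\hat X_r)\,dr$. It is strictly increasing and exceeds $t_*$ at time $t_1$. By optional stopping, $\hat X\circ(\hat X^c)^{-1}$ solves the martingale problem for $\cL$, and almost surely it does not jump at $t_*$. So cutting a curve where its clock reaches $t_*$ is almost surely continuous at $\hat{\mathbf X}$. After dropping the coordinate $U$, this operation sends $\Gamma^\eps$ to $\mathbf X^\eps$, and $\hat{\mathbf X}$ to a copy of $\mathbf X$.
\end{proof}

\begin{remark}\label{example}
Let $\alpha<2$. For frozen $x$, the rescaled Birkhoff sums of $b(x,\cdot)$ converge to $\kappa(x)^{1/\alpha}V(x)L$. The uncoupled theory thus suggests the equation $dX=\bar a\,dt+(\kappa^{1/\alpha}V)(X)\diamond dL$. It agrees with \eqref{SDE} when $\kappa$ is constant, but not in general.

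To see this, let $d=1$ and let $T$ be the map of \cite{LSV}, with branches $y+2^\gamma y^{1+\gamma}$ and $2y-1$. Take a smooth cut-off $\zeta$ that equals $1$ near $0$ and vanishes on $[1/4,1]$, and a small, smooth, non-constant function $\nu$. Put $\Theta_x(y):=y+\nu(x)y\zeta(y)$ and $T_x:=\Theta_x^{-1}\circ T\circ\Theta_x$. These maps satisfy a) and b) of Assumption A. The conjugacy shows that $\kappa$ is a constant multiple of $1+\nu$. Choose $a=0$, and $b=b^U$ as in \eqref{extra}. Then $V=1$, and the limit is the forward equation
\[
 dX_t=\kappa(X_{t-})^{1/\alpha}\,dL_t .
\]
From $x$, it makes jumps larger than $r$ at rate $\kappa(x)r^{-\alpha}$. For the Marcus equation the rate is $\big(\int_x^{x+r}\kappa^{-1/\alpha}\big)^{-\alpha}$, so the two generators differ.
\end{remark}

\begin{remark}
The coefficient $\beta$, the discontinuity $q$ and the right branch may all depend on the slow variable. The exponent $\gamma$ may not, and we make no claim for variable exponents.
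\end{remark}

\appendix
\section{Frozen Transfer Operators}
We prove Lemma \ref{frozen} with a standard coupling argument, cf.\ \cite{KKM2}.

\begin{proof}
Fix $m\ge1$. By Lemma \ref{apriori}, the maps $\phi_{x,n}$ satisfy the assumptions of Lemma \ref{cone} with $r=m$. So there are $K$ and $\lambda'<1$, independent of $x$, such that $P_x$ maps $\cC(K)$ into $\cC(\lambda'K)$. Also, $P_x$ preserves integrals. With $\eta:=(1-\lambda')e^{-K_1}$, it follows that
\[
 P_x\psi-\eta\int\psi\in\cC(K)\qquad\text{for }\psi\in\cC(K).
\]
Hence, if $\psi_1,\psi_2\in\cC(K)$ both have integral $M$, then $P_x(\psi_1-\psi_2)$ is a difference of two elements of $\cC(K)$ with integral $(1-\eta)M$. Every $\psi\in C^\infty$ with $\int\psi=0$ is such a difference, namely $(\psi+M)-M$ with $M=C\|\psi\|_{C^m}$. Therefore
\[
 \|P_x^k\psi\|_{C^m}\le C(1-\eta)^k\|\psi\|_{C^m}\qquad\text{if }\int\psi=0 .
\]
Thus $W_x:=\sum_{k\ge0}P_x^k$ is bounded on centred functions in every $C^m$ norm with $m\ge1$, uniformly in $x$. The limit
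\[
 h_x:=\lim_kP_x^k1=1+W_x(P_x1-1)
\]
is an invariant density. It lies in $\cC(K)$, so it is bounded away from zero. The operator $\cR_x\psi:=W_x(\psi-h_x\int\psi)$ satisfies the required identity.

By \eqref{Pn}, $\|\partial_x^lP_x\psi\|_{C^m}\le C\|\psi\|_{C^{m+l}}$. The resolvent identity $W_{x'}-W_x=W_{x'}(P_{x'}-P_x)W_x$ shows first that $W_x\psi$ is continuous in $x$, and then that it is differentiable, with $\partial_iW_x=W_x(\partial_iP_x)W_x$. Iterating this formula, each derivative in $x$ costs one derivative of $\psi$. This gives the smoothness of $h$ and the bounds on $\cR_x$.

Finally,
\[
 \int\hat F_x\psi=\sum_{n\ge1}\int\Big(\sum_{j=1}^nF(x,\phi_{x,j})\Big)P_{x,n}\psi .
\]
The inner sum and its $x$-derivatives are $O(n)$. So the last claim follows from \eqref{Pn} and $\sum_nn^{-\alpha}<\infty$.
\end{proof}

\end{document}
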